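\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{question}{Question}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cU}{\mathcal U}
\newcommand{\DD}{\Delta}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Diff}{Diff}

\title[Whitney equisingularity and simultaneous resolution]{Whitney equisingularity and simultaneous resolution. Case of codimension 3}
\author{Claude}
\date{Autonomous unpublished manuscript}

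\begin{document}

\begin{abstract}
B. Teissier showed that a family of singularities with a strong simultaneous resolution satisfies Whitney's conditions, and asked about the converse. The converse is classical for curves and was proved by Laufer for isolated surface singularities in $\C^3$. We prove it for all complex algebraic families of dimension at most three, with no restriction on the singular locus, the embedding dimension or the number of parameters. We also show that a topologically trivial algebraic family of reduced surfaces in $\C^3$, with arbitrary singularities, has a simultaneous embedded resolution. Both results follow from an analogue of Zariski's discriminant criterion for projections with two-dimensional fibres.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

O. Zariski proved that three properties of a family of plane curve singularities are equivalent: the discriminant of a projection is nonsingular, Whitney's conditions hold, and the singularities can be resolved simultaneously. In higher dimension each of them is the source of a theory of equisingularity, and a basic problem is to compare these theories, see \cite{Li}. The discriminant criterion leads to the dimensionality type, studied for families of surfaces by Parusi\'nski and P\u aunescu \cite{PP}. Already for surfaces it is strictly stronger than Whitney's conditions.

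Teissier \cite{T1} defined strong simultaneous resolutions, showed that their existence implies Whitney's conditions, and raised the question of the converse. Laufer \cite{La} answered it positively for isolated surface singularities in $\C^3$. His proof depends on the minimal resolution and its intersection form, which have no counterpart for threefolds. In higher dimension, simultaneous resolutions have been constructed for special classes, notably for Newton non-degenerate $\mu$-constant deformations by Leyton-\'Alvarez, Mourtada and Spivakovsky \cite{LMS}. Our main theorem answers Teissier's question for threefolds.

\begin{thm}\label{thm:main}
Let $X$ be a complex algebraic variety with an algebraic Whitney stratification. Let $\Sigma$ be a stratum whose codimension in $X$ at a point $P\in\Sigma$ is $1$, $2$ or $3$. Let $X\to T$ be a morphism to a nonsingular variety whose restriction to $\Sigma$ is \'etale at $P$. Then there are an analytic neighbourhood $U$ of $P$, a projective bimeromorphic morphism $\rho:\wt X\to U$ and a divisor $E\subset\wt X$ such that:
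\begin{enumerate}
\item $\wt X$ is smooth over $T$ and $E$ has simple normal crossings relative to $T$.
\item $\rho$ is an isomorphism over the open strata, and it identifies $\wt X\setminus E$ with an open subset of the normalization of $U$.
\item The scheme $\rho^{-1}(\Sigma)$ is a divisor supported in $E$.
\end{enumerate}
\end{thm}

Thus $\rho$ resolves every fibre and $\rho^{-1}(\Sigma)$ is locally trivial over $T$, so $\rho$ is a \emph{strong simultaneous resolution}. No base change is needed, and we do not assume that $X$ is normal or that the family is flat.

\begin{cor}\label{cor:equiv}
Let $\Sigma$ be a nonsingular subvariety of codimension $1$, $2$ or $3$ in an equidimensional complex algebraic variety $X$, with $X\setminus\Sigma$ nonsingular. For $P\in\Sigma$ the following conditions are equivalent:
\begin{enumerate}
\item The pair $(X\setminus\Sigma,\Sigma)$ satisfies Whitney's conditions near $P$.
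\item For some local projection $X\to T$, \'etale on $\Sigma$, there is a resolution as in Theorem \ref{thm:main}.
\item There is such a resolution for every such projection.
\end{enumerate}
\end{cor}

The same method applies to embedded resolutions of the families considered in \cite{PP}, that is, of surfaces in $\C^3$ that may be singular along curves.

\begin{thm}\label{thm:embedded}
Let $f(x,t)$ be a regular function near the origin of $\C^3\times T$ such that $f(x,0)$ defines a reduced surface germ, and let $V=f^{-1}(0)$. The following conditions are equivalent:
\begin{enumerate}
\item $|\partial f/\partial t|\le C\,|\partial f/\partial x|$ near the origin, for some constant $C$.
\item Some neighbourhood of the origin has a projective modification, isomorphic outside $\Sing V$ and smooth over $T$, in which the preimage of $V$ has simple normal crossings relative to $T$.
\end{enumerate}
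Both conditions hold if the germ $V\to T$ is topologically trivial.
\end{thm}

For isolated singularities, condition (1) expresses the constancy of the Milnor number. The recent preprint \cite{OA} proves that such one-parameter families are topologically trivial. We do not use that result.

Theorems \ref{thm:main} and \ref{thm:embedded} are proved in Section \ref{sec:mainproof}. They are deduced from one technical result, Theorem \ref{thm:criterion}. Where Zariski uses a finite projection with nonsingular discriminant, we use a projection with nonsingular discriminant whose fibres are surfaces. The Puiseux theorem with parameter is then replaced by stable reduction in the sense of Koll\'ar and Shepherd-Barron \cite{KSB}.

The proof of Theorem \ref{thm:criterion} has two parts. In Section \ref{sec:good} we assume that a stable model exists and that its double curves persist along the discriminant, and we construct a locally trivial model. There we use the fact that monodromy counts triple points, familiar from degenerations of K3 surfaces \cite{FS}. In Section \ref{sec:proof} we achieve this assumption by blowing up the base, and then show that each blowing-up was unnecessary. This strategy goes back to the extension theorem of de Jong and Oort for curves \cite{dJO}. For surfaces it requires a theorem of Wei \cite{We}, which extends work of Popa and Schnell, and a new argument with periods along the double curves.

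\subsection{Notation}
Varieties are complex, reduced and possibly reducible. Local arguments are made in the analytic topology, and we shrink neighbourhoods without mention. We write $t_1,\dots,t_l$ for local coordinates on $(T,0)$. The terms snc, klt, plt, dlt, lc, slc, lc centre, lc place and different are used as in \cite{K1}. By \emph{canonical resolution} we mean resolution and principalization as in \cite{BM}. It commutes with local isomorphisms, so it preserves local triviality over a base.

\section{Stable families}\label{sec:stable}

\subsection{Results from birational geometry}
We use the following known facts.

\begin{enumerate}
\item[(F1)] Let $\cY$ be normal and let $\beta_i$ be coordinates on a nonsingular variety $B$ at $b$. A morphism $(\cY,\DD)\to B$ is \emph{locally stable} at a point over $b$ if and only if $(\cY,\DD+\sum\dv\beta_i)$ is lc there. It is then flat with slc fibres, it stays locally stable after base change, and $(\cY,\DD)$ stays lc when the preimage of any snc divisor of $B$ is added \cite[4.54, 4.55]{K2}.
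\item[(F2)] A klt pair, projective over a variety and with relatively big log canonical class, has a relative log canonical model \cite{BCHM}. An lc pair has a projective crepant $\Q$-factorial dlt modification whose exceptional divisors have coefficient $1$ \cite[\S1.4]{K1}.
\item[(F3)] A klt Gorenstein surface germ is smooth or Du Val. A non-normal slc Gorenstein surface germ is a normal crossing $xy=0$, a pinch point or a degenerate cusp. At a degenerate cusp, the residue of a generator of the dualizing sheaf has a pole on every branch of the conductor \cite[\S4]{KSB}.
\item[(F4)] Consider a crepant dlt modification of a normal lc pair and a point $y$ of the latter. Among the lc centres of the modification whose images contain $y$, the minimal ones all have the same dimension and the same image \cite[4.40]{K1}.
\item[(F5)] On a projective snc pair of log general type, every holomorphic logarithmic one-form has a zero \cite[Theorem 1]{We}.
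\end{enumerate}

\subsection{Log canonical and stable models}\label{ssec:models}
An \emph{orbifold} is a klt pair of dimension $1$ or $2$ whose boundary has coefficients $1-1/m$ with integers $m\ge3$. A \emph{family of orbifolds} is a morphism that is, locally on the source, the projection of the product of an orbifold and the base. Put $B_0=\C\times T$, with coordinates $(s,t)$ and origin $o$. We consider the following data.
\begin{enumerate}
\item[$(*)$] A morphism of varieties $X\to B_0$, a point $P$ of the fibre $X_o$, and a projective morphism $Y^\circ\to X^\circ=X\setminus\{s=0\}$. A boundary $\DD^\circ$ such that $(Y^\circ,\DD^\circ)\to B_0\setminus\{s=0\}$ is a family of orbifolds of dimension $d$, and $K_{Y^\circ}+\DD^\circ$ is ample over $X^\circ$.
\end{enumerate}
These data pull back by any morphism $(B,b)\to(B_0,o)$ with $B$ nonsingular and $s\not\equiv0$ on $B$. We write $X_B=X\times_{B_0}B$. On every model, $\DD$ denotes the closure of the pull-back of $\DD^\circ$.

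Let $D\subset B$ be an snc divisor containing $\{s=0\}$. The \emph{lc model} $Y_B$ is a normal extension of the family across $D$, projective over $X_B$, such that $(Y_B,\DD+S)$ is lc and $K+\DD+S$ is ample over $X_B$. Here $S$ is the reduced preimage of $D$. It is unique, because its section algebra consists of the log pluricanonical forms of the family over $B\setminus D$ that have at most logarithmic poles along all divisors over $D$. To construct it, take a log resolution of any projective extension. Give coefficient $1$ to the divisors over $D$ and $1-\varepsilon$ to the other exceptional divisors. Subtracting a small multiple of the pull-back of $D$ makes the pair klt, so (F2) applies.

For $x\in X_o$, a \emph{stable model at $(x,b)$} is an extension $(\cY,\DD)$ of the family that is locally stable over $B$ and projective over a neighbourhood of $(x,b)$ in $X_B$, with $K+\DD$ relatively ample. By (F1) it is the lc model for every $D$. Hence it is unique, and it commutes with base change.

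A \emph{Kummer cover} of $(B,b)$ is a cover $\beta_i=\sigma_i^{n_i}$, where the $\beta_i$ are coordinates in which $s$ is a monomial times a unit. If it is branched only along $D$, the normalized pull-back of $Y_B$ is again the lc model.

\begin{lem}\label{lem:kummer}
{\rm(1)} If there is a stable model at $(x,b)$ over some Kummer cover, then there is one over a Kummer cover branched only along $s=0$.

{\rm(2)} Let $\dim B=2$ and $D=\{\beta_1\beta_2=0\}$. There is a stable model at $(x,b)$ over some Kummer cover if and only if no component of $S\subset Y_B$ that meets the fibre over $(x,b)$ is mapped to the point $b$.
\end{lem}

\begin{proof}
(1) Divide the model by the Galois groups of those $\sigma_i$ that do not divide $s$. The quotient map ramifies exactly along their divisors, with orders $n_i$. So the criterion of (F1) passes to the quotient.

(2) If there is such a model, then by (1) and base change there is one over a cover branched along $D$. Its quotient $Y_B$ is then equidimensional over $B$. Conversely, suppose that every component of $S$ dominates a branch of $D$. Then $\dv(\sigma_1\sigma_2)$ is reduced on the normalized pull-back when the $n_i$ are sufficiently divisible, and (F1) applies.
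\end{proof}

\subsection{Thickness of double curves}\label{ssec:thickness}
Let $d=2$ and let $\cY$ be a stable model. A \emph{double curve} is a component $C$ of the non-normal locus of the fibre $\cY_b$. Outside a finite subset of $C$, the fibre has normal crossings and $\DD=0$. By the Morse lemma with parameters, which holds in the \'etale topology, $\cY$ is given there by
\begin{equation}\label{eq:morse}
xy=h(w,\beta),\qquad h(w,0)\equiv0 .
\end{equation}
The \emph{thickness} $I_C\subset\mathcal O_{B,b}$ is the ideal generated by the Taylor coefficients of $h$ with respect to $w$. It is the smallest ideal modulo which the critical scheme of $\cY\to B$ is flat, and by analytic continuation it does not depend on the point of $C$. It commutes with base change. Its zeros lie in $s=0$, because the other fibres are normal. So a principal thickness is generated by a monomial whenever $s$ is a monomial times a unit.

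\begin{lem}\label{lem:cartier}
Consider the germ $xy=\sigma^ag(w,\sigma,t)$, where $a>0$ and $\sigma\nmid g$. The two branches of $\sigma=0$ are $\Q$-Cartier if and only if $g$ is a unit.
\end{lem}

\begin{proof}
If $g$ is a unit, then $\dv x$ and $\dv y$ are multiples of the branches. Otherwise the divisors $\{x=\sigma=0\}$ and $\{y=g=0\}$ meet in codimension $3$, so the first is not $\Q$-Cartier.
\end{proof}

The \emph{index one cover} at $y\in\cY_b$ is the cyclic cover on which $K+\DD$ pulls back to a Cartier canonical divisor. In codimension one it ramifies only along $\DD$, with order $m$ along a component of coefficient $1-1/m$. It is a Gorenstein locally stable family without boundary. Over $s\ne0$ it is locally trivial, with at worst Du Val singularities. The coefficients of $\DD$ exceed $1/2$, so $\Supp\DD$ meets $\cY_b$ in a generically reduced curve. Therefore the double curves of the cover lie over those of $\cY_b$, and they have the same thickness.

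\begin{lem}\label{lem:milnor}
Consider such a cover over a base with coordinates $(\sigma,t)$, where $\{s=0\}=\{\sigma=0\}$. Suppose that the double curves through $y$ have principal thickness. Then the intersections $M_{\sigma,t}$ of its fibres with a small ball centred at $y$ form a topological fibre bundle over $\sigma\ne0$, for $(\sigma,t)$ small.
\end{lem}

\begin{proof}
Near $y$, at every other point of the central fibre, the family is smooth or has the form $xy=\sigma^a$ with a free variable $w$. Choose a sphere transverse to the smooth part of this fibre and to its double curves. It is then transverse to all nearby fibres. Since the family is locally trivial over $\sigma\neq0$, Ehresmann's argument applies in orbifold charts.
\end{proof}

\section{Families with nonsingular discriminant}\label{sec:criterion}

\begin{defn}
The data $(*)$ are \emph{good at $(x,b)$} if there is a stable model at $(x,b)$ over some Kummer cover and, when $d=2$, every double curve that meets the fibre over $x$ has principal thickness.
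\end{defn}

By faithful flatness, the second condition does not depend on the cover. Goodness is preserved by pull-back to any nonsingular base on which $s$ is a monomial times a unit.

\begin{defn}
A space over $B_0$ with a boundary $\DD$ is \emph{trivial} at a point if, near this point, every $\partial/\partial t_i$ lifts to a holomorphic vector field that annihilates $s$ and is tangent to $\Supp\DD$.
\end{defn}

The flows of these fields make the germ a product over $T$. By averaging, triviality passes to the quotient by a finite group that fixes $t$ and $s$. The resulting fields are tangent to the branch locus.

\begin{thm}\label{thm:criterion}
In the situation $(*)$, suppose that the fibres of $X\to B_0$ have dimension at most $d$, and that $Y^\circ\to X$ contracts no component of a fibre over $B_0$. Suppose that the data are good at $(x,o)$ for all $x\in X_o\setminus\{P\}$ near $P$.

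Then they are good at $(P,o)$. Moreover, $Y^\circ$ extends to a normal analytic space $\wt Z$, projective over a neighbourhood of $P$, that is trivial at every point. This space coincides with the lc model $Y_{B_0}$ wherever the latter is a family of orbifolds.
\end{thm}

We prove Theorem \ref{thm:criterion} in Section \ref{sec:proof}.

\section{Proof of Theorems \ref{thm:main} and \ref{thm:embedded}}\label{sec:mainproof}

\subsection{Proof of Theorem \ref{thm:main}}
After an \'etale base change we have $X\subset\C^r\times T$ and $\Sigma=\{0\}\times T$. We treat the components of $X$ separately, so let $X$ have pure dimension $l+d+1$ with $0\le d\le2$. Let $X^\nu$ be its normalization. We argue by induction on $d$, and we prove in addition that $E$ contains the preimages of the strata of codimension one.

By \cite[Chapters V and VI]{T2}, a generic hyperplane containing $\Sigma$ is not a limit at $P$ of hyperplanes tangent to the other strata. Moreover, its intersections with these strata satisfy Whitney's conditions along $\Sigma$. Choose successively generic linear forms $\ell_1,\dots,\ell_d$ on $\C^r$ and refine the stratification by their zeros. Then choose one more generic form $s$. Near $P$ the following hold.
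\begin{itemize}
\item By Whitney's condition (a), $(s,t)$ is a submersion on every stratum except $\Sigma$.
\item The strata of dimension $l+1$ do not meet $s=0$.
\item By normal pseudo-flatness \cite{H1}, $J=(s,\ell_1,\dots,\ell_d)$ is a reduction of the ideal of $\Sigma$.
\end{itemize}

If $d=0$, then $X\to B_0$ is finite, and \'etale over $s\ne0$. So $X^\nu$ is a disjoint union of covers $s=\sigma^n$, and the theorem holds with $\wt X=X^\nu$.

Let $d\ge1$. Let $H\subset X^\nu$ be the closure of the preimage of the refined strata of codimension one, and let $H_0\subset H$ be defined in the same way by the original strata. Apply the inductive hypothesis along the strata other than $\Sigma$, completing $(s,t)$ to coordinates on each of them. Locally over $X\setminus\Sigma$ we obtain a resolution $(\wt Y,\wt E)$ that is snc relative to $B_0$. The divisor $\wt E$ contains the exceptional locus and the transform of $H$. Along the strata of codimension at most one, this resolution is $(X^\nu,H)$.

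\begin{lem}\label{lem:orbifold}
There are data $(*)$ in which $Y^\circ$ is a modification of $X^\nu\setminus\{s=0\}$, isomorphic outside $H_0\cup\Sing X^\nu$, and $\Supp\DD^\circ$ is the union of the transform of $H$ and the exceptional locus.
\end{lem}

\begin{proof}
If $d=1$, take $Y^\circ=X^\nu\setminus\{s=0\}$ and $\DD^\circ=\frac23H$.

Let $d=2$, and let $X^\nu_\eta$ be the generic fibre over $B_0$. The minimal model program for surfaces gives a modification $Y_\eta\to X^\nu_\eta$, isomorphic where $(X^\nu_\eta,H_\eta)$ is snc, such that $(Y_\eta,\Theta)$ is dlt and $K+\Theta$ is relatively nef. Here $\Theta$ is the sum of the transform of $H_\eta$ and all exceptional curves. By negative definiteness there is an effective $\Q$-divisor $A$ with support $\Theta$ such that $-A$ is relatively ample. Rescale it so that its coefficients are of the form $1/m$ with $m\ge3$. Then $(Y_\eta,\Theta-A)$ is an orbifold with relatively ample log canonical class. By (F2) it extends to a klt pair $(Y^\circ,\DD^\circ)$ with $K+\DD^\circ$ ample over $X^\circ$ and with all components of $\DD^\circ$ dominating $B_0$.

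We compare this pair locally with $(\wt Y,\wt E)$. By the negativity lemma on a general fibre, the components of $\Theta$ are lc places of $(\wt Y,\wt E)$. After blowing up strata of $\wt E$, they are components of $\wt E$. Let $\wt\DD$ be the divisor supported in $\wt E$ for which $K+\wt\DD$ is the pull-back of $K+\DD^\circ$ on a general fibre. Its coefficients are less than $1$. Every curve contracted by $\wt Y\to X$ is a fibre of a component of $\wt E$, and so deforms to a general fibre. Hence $K+\wt\DD$ is nef over $X$.

On a common resolution with maps $p$ to $\wt Y$ and $q$ to $Y^\circ$, put
\[
G=p^*(K+\wt\DD)-q^*(K+\DD^\circ).
\]
Then $p_*G=0$ and $-G$ is $p$-nef, so $G\ge0$. A divisor that is exceptional over $\wt Y$ and does not dominate $B_0$ has positive discrepancy for $(\wt Y,\wt\DD)$. Indeed, adding the preimage of a smooth hypersurface of $B_0$ gives a plt pair. If such a divisor appeared on $Y^\circ$, its coefficient in $G$ would be negative. So all divisors of $Y^\circ$ appear on $\wt Y$. Thus $q_*G=0$, and $G=0$ because $G$ is $q$-nef.

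Consequently $\wt Y\to Y^\circ$ is a crepant morphism that contracts the fibres of certain components of $\wt E$. By (F1), $(Y^\circ,\DD^\circ)$ is locally stable over $B_0$, and its fibres are klt. A contracted configuration maps to a section along which the fibres have constant topological type. There the index one cover is a deformation of a Du Val singularity of constant type, and hence is trivial. So $(Y^\circ,\DD^\circ)$ is a family of orbifolds.
\end{proof}

At the points of $\{s=0\}\setminus\Sigma$, the pair $(X^\nu,\DD)$ is a stable model with smooth fibres. So Theorem \ref{thm:criterion} gives a space $\wt Z\to X^\nu$. Its trivializing vector fields annihilate $s$ and are tangent to each component of $\Supp\DD$. They are therefore tangent to each $\dv\ell_i$, and they preserve $J\mathcal O_{\wt Z}$.

Let $R\subset\wt Z$ be the preimage of the union of $\Sigma$, $H_0$ and $\Sing X^\nu$. Outside $R$, the map $\wt Z\to X^\nu$ is an isomorphism. The set $R$ is the union of the zeros of $J$, of $\Sing\wt Z$ and of some components of $\Supp\DD$, so it is preserved too. Take the canonical resolution of $\wt Z$ and of the product of $J$ with the ideal of $R$. We obtain a pair $(\wt X,E)$ satisfying (1), (2) and the additional assertion. On $\wt X$ the ideal generated by $J$ is invertible, hence integrally closed, hence equal to the ideal of $\rho^{-1}(\Sigma)$. This gives (3). \qed

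\smallskip
Corollary \ref{cor:equiv} follows. Its remaining implication (2)$\Longrightarrow$(1) is due to Teissier \cite{T1}. The trivializing fields on $\wt X$ preserve the ideal of $\Sigma$, which gives Verdier's condition (w) and hence Whitney's conditions.

\subsection{Proof of Theorem \ref{thm:embedded}}
Let $\mathcal C$ be the space of limits, at points of $V$, of the directions of $df=(\xi,\tau)$ at points outside $V$. Here $\xi=\partial f/\partial x$ and $\tau=\partial f/\partial t$. Condition (1) says that $\xi\neq0$ on $\mathcal C$ near the origin.

Assume (2). Locally on the modification, $f$ is a monomial in suitable fibre coordinates. Differentiating with respect to $t$ in these coordinates gives (1), by compactness of the fibre over the origin.

Assume (1). Put $s=f$, and let $X$ be a Zariski neighbourhood of the origin in which $(f,t)$ is a submersion outside $\Sing V$. Take $Y^\circ=X^\circ$ and $\DD^\circ=0$. These data are good at the smooth points of the surface $V_0=X_o$.

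Let $x$ be a general point of a curve in $\Sing V_0$, and let $u$ be a linear form on $\C^3$ that is not constant on this curve. By the existence of Thom stratifications \cite{H2}, the form $\xi\,dx+\tau\,dt$ vanishes on every subvariety of $\mathcal C$. So at the points of $\mathcal C$ over $x$, the nonzero covector $\xi$ annihilates the tangent to the curve, and it is not proportional to $du$. Hence near $x$ the map $(f,u,t)$ is a submersion outside $\Sing V$, and its fibre through $x$ is a reduced curve.

Apply Theorem \ref{thm:criterion} at $x$ with $d=1$ and parameters $(u,t)$. It gives a stable model over a cover $s=\sigma^n$. Its nodes are smoothed whenever $\sigma\ne0$, so they have the form $yz=\sigma^a$. Viewed over $(\sigma,t)$, this is a stable model with principal thickness. Thus the data are good at all points of $V_0\setminus\{0\}$ near the origin. Now apply Theorem \ref{thm:criterion} with $d=2$. The canonical resolution of $\wt Z$ and of the ideal $(f)$ gives (2).

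Finally, suppose that $V\to T$ is topologically trivial. Then $\C_V$ has no vanishing cycles near the origin for any nonzero linear function $g$ of $t$. Since $\C_V$ is perverse up to shift, $dg$ lies outside its microsupport \cite{Ma}. This microsupport contains the cone over $\mathcal C$ \cite{BMM}, so (1) holds. \qed

\subsection{Open questions}
\begin{question}
Does Theorem \ref{thm:main} hold for complex analytic spaces? We use algebraicity in the results quoted from birational geometry, in particular in Section \ref{ssec:onepar}.
\end{question}

\begin{question}
Can the resolution of Theorem \ref{thm:main} be chosen canonically, and hence globally along $\Sigma$?
\end{question}

\section{Local triviality at good points}\label{sec:good}

In this section we assume only that the data $(*)$ are good at $(P,o)$. Let $Y$ be the lc model for $D=\{s=0\}$. If $d=2$, let $Z\to Y$ be any $\Q$-factorial dlt modification of $(Y,\DD+S)$. If $d=1$, let $Z=Y$. The map $Z\to Y$ is an isomorphism wherever $Y$ is a family of orbifolds. For a component $F$ of $S\subset Z$, let $F^\circ$ be the set of points of $F\setminus\Supp\DD$ at which $Z$ and $S$ are nonsingular.

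\begin{prop}\label{prop:good}
The following hold near the fibre of $Z$ over $P$.
\begin{enumerate}
\item There is a normal projective modification $\wt Z\to Z$ that is trivial at every point. It is an isomorphism wherever $Y$ is a family of orbifolds.
\item Every pair $(F,F\setminus F^\circ)$ is locally a product over $T$.
\end{enumerate}
\end{prop}

For $d=1$ this is immediate, because the index one covers of the stable model are smooth or of the form $xy=\sigma^a$. From now on $d=2$.

\subsection{Du Val singularities}
We recall the description of their deformations due to Brieskorn and Grothendieck, see \cite{Sl}. The miniversal deformation of $U_0=\C^2/\Gamma\subset\C^3$ has base $\mathfrak h/W$, where $W$ is the corresponding Weyl group. Its pull-back to $\mathfrak h$ has a weighted homogeneous equation $\Phi(x,\xi)=0$. The weights $w_i$ of the $x_i$ come from $\C^2$, and $\xi$ has weight $2$. The singularities of the fibre over $\xi$ are given by the system of roots that vanish at $\xi$.

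\begin{lem}\label{lem:duval}
Let $\cU$ be a deformation of $U_0$ over $(\sigma,t)$ that is locally trivial over $\sigma\ne0$. Let a finite group $G$ act on $\cU$, fixing $t$ and multiplying $\sigma$ by a character. Then $\{\sigma=0\}$ is $G$-isomorphic to $U_0\times T$. There is a normal $G$-equivariant projective modification of $\cU$ that is trivial at every point and is an isomorphism outside $\{0\}\times T\subset U_0\times T$.
\end{lem}

\begin{proof}
The action on $U_0$ lifts to a finite group acting on $\C^2$, which we linearize. So $G$ acts linearly on the miniversal deformation and preserves the weights. By equivariant versality, $\cU$ is induced by an equivariant map to $\mathfrak h/W$.

Over $\sigma\ne0$ the singularities of the fibres have constant type. So, after replacing $\sigma$ by a root and enlarging $G$, this map lifts to $\xi(\sigma,t)\in\mathfrak h$. The replacement is harmless, because we can divide by its Galois group at the end. For each root $\alpha$, the function $\alpha(\xi)$ is zero or vanishes exactly on $\sigma=0$. Hence $\xi(0,t)=0$, which proves the first assertion. If $\xi\equiv0$, no modification is needed. Otherwise we may assume
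\[
\xi=\sigma^{2k}\eta(\sigma,t),\qquad k\ge1,\quad \eta(0,0)\ne0 .
\]

Perform the weighted blowing-up $x_i=v^{kw_i}x_i'$, $\sigma=v\sigma'$, which is equivariant. The transform of $\cU$ is the quotient by $\C^*$ of
\[
\Phi\bigl(x',\sigma'^{\,2k}\eta(v\sigma',t)\bigr)=0,\qquad (x',\sigma')\ne0 .
\]
Where $\sigma'=0$, a slice $x_i'=1$ is smooth over $(v,\sigma',t)$, so these points are trivial. The chart $\sigma'=1$ is the family $\Phi(x',\eta(\sigma,t))=0$. Its central fibre has finitely many Du Val points, each of Milnor number smaller than that of $U_0$. We conclude by induction, treating one point in each orbit together with its stabilizer.
\end{proof}

\subsection{Reduction to Gorenstein families}\label{ssec:gorenstein}
Take the normalized pull-backs of $Y$ and $Z$ by $s=\sigma^n$, with $n$ so divisible that the first is a stable model and $\dv\sigma$ is reduced on the second. Fix a point $y$ of the stable model over $P$. Pull both spaces back to the index one cover at $y$, and normalize. We obtain a crepant morphism
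\[
\pi:\cZ\to\cY
\]
of Gorenstein locally stable families over $(\sigma,t)$, which is an isomorphism over $\sigma\ne0$. Locally over $Y$, the space $Z$ is the quotient of $\cZ$ by a finite group. Let $\omega$ generate the relative dualizing sheaf of $\cY$ at $y$. It also generates that of $\cZ$. We write $\cY_t$ and $\cZ_t$ for the threefolds obtained by fixing $t$.

Let $E_i\subset\cZ$ be the reduced preimages of the components of $S$. They are $\Q$-Cartier, and $\dv\sigma=\sum E_i$. For $j=1,2$, let $E^{(j)}$ be the set of points that lie on at least $j+1$ of the $E_i$. Since $Z$ is dlt, every lc centre of $(\cZ,\dv\sigma)$ of codimension greater than $j$ lies in $E^{(j)}$. The same is true of $\cZ_t$ for general $t$. Our task is to control the special value $t=0$.

Apply semistable reduction \cite{KKMS} and then the minimal model program to $\cZ_0$. After a base change $\sigma=\tau^e$ we get a crepant $\Q$-factorial dlt modification $\mathcal W$, isomorphic over $\tau\ne0$, whose central fibre is reduced. At a triple point it has the form $x_1x_2x_3=\tau$. At the other points of a double curve, the residue of $\omega$ has no pole. By (F3) and Lemma \ref{lem:cartier}, $\mathcal W$ has the form $xy=\tau$ there. The remaining points of its central fibre are smooth or Du Val.

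For a point $z$ in the central fibre of $\cZ_0$ or $\cY_0$, put $k(z)=2$ if a triple point of $\mathcal W$ lies over $z$. Otherwise put $k(z)=1$ if a double curve of $\mathcal W$ meets the fibre over $z$, and $k(z)=0$ if none does. If $k(z)=0$, the pair is plt at $z$, so the central fibre is smooth or Du Val there. If $z$ is a degenerate cusp, then $k(z)=2$. Indeed, a double curve through $z$ is dominated by a double curve of $\mathcal W$, and on the latter the residue of $\omega$ has a pole over $z$.

\begin{lem}\label{lem:toric}
Let $z$ be a point of the central fibre of $\cZ_0$.
\begin{enumerate}
\item If $z\in E^{(2)}$, then $(\cZ,z)$ is a finite quotient of $\{x_1x_2x_3=\sigma\}\times T$.
\item If $z\in E^{(1)}$ and $k(z)\le1$, then $(\cZ,z)$ has the form $xy=\sigma^a$.
\item Over a point where $\cY$ has the form $xy=\sigma^a$, the space $\cZ$ is the product of a crepant partial resolution of this surface and the space of $(w,t)$.
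\end{enumerate}
In all three cases $\cZ$ is trivial at the points considered.
\end{lem}

\begin{proof}
(1) Pass to a finite Galois cover, \'etale in codimension one, on which the $E_i$ are Cartier. Let $x_1,x_2,x_3$ be equations of three of them through $z$. By (F1), the map $(x_1,x_2,x_3,t)$ is locally stable. Its fibres have dimension zero, so it is \'etale. By log canonicity no other $E_i$ contains $z$.

(2) The germ of the central fibre is reducible and is not a degenerate cusp. So it has normal crossings, and $\cZ$ has the form \eqref{eq:morse}. Since $\dv\sigma$ is reducible at $z$, the function $\sigma$ divides $h$. Lemma \ref{lem:cartier} now applies.

(3) All crepant divisors appear on the product of the minimal resolution with the space of $(w,t)$. The exceptional curves of this product move in divisors. So the transform to it of a $\pi$-ample linear system, having no fixed component, is relatively nef. By the negativity lemma it defines a morphism onto $\cZ$, which contracts some of these families of curves.
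\end{proof}

\subsection{The monodromy argument}

\begin{lem}\label{lem:key}
Let $z\in\pi^{-1}(y)$ and $k(z)=j\ge1$. Then $z\in E^{(j)}$.
\end{lem}

\begin{proof}
We work over the open ball of Lemma \ref{lem:milnor}, and we write $M_t=M_{\sigma,t}$ for a small $\sigma>0$. Let $\psi$ and $\psi_t$ be the complexes of nearby cycles of $\sigma$ on $\cZ$ and on $\cZ_t$, with complex coefficients. They are perverse up to shift. Let $N$ be the logarithm of the unipotent part of their monodromy.

\emph{Step 1. Localization of $N^j$.} Let $A\subset\{\sigma=0\}$ be closed and proper over $T$. Suppose that $N^j=0$ on $U\setminus A$ for a neighbourhood $U$ of $A$. Perverse sheaves have no extensions of negative degree, so $N^j|_U$ lifts uniquely to a morphism $\psi\to R\Gamma_A\psi$. Take direct images to $T$. By Lemma \ref{lem:milnor} we obtain a map and a form
\[
\nu_A:H^2(M_t)\to H^2_c(M_t),\qquad q_A(\gamma)=\int_{M_t}\nu_A(\gamma)\cup\bar\gamma,
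\]
that are independent of $t$.

The same construction applies to $\psi_t$ and compact subsets of $\cZ_t$. Uniqueness of the lift has two consequences. First, if $\cZ$ is trivial on $U\setminus A$, then $\psi$ restricts to $\psi_t$ there, and so $q_A=q_{A\cap\cZ_t}$. Secondly, if $N^j$ vanishes on $\psi_t$ outside disjoint compact subsets $A_1,\dots,A_m$ of $A\cap\cZ_t$, then $q_{A\cap\cZ_t}=\sum q_{A_i}$.

\emph{Step 2. Local contributions.} The complex $\psi_0$ is the direct image of the nearby cycles of $\mathcal W$, whose operator $N$ is $e$ times that of $\psi_0$. At a Du Val point we have $N=0$, since there is a simultaneous resolution after base change. Near the other points we use the standard description of nearby cycles for normal crossings \cite[\S3.6]{Sa}. It shows that $N^2$ vanishes outside the triple points, and that a triple point $p$ contributes
\begin{equation}\label{eq:triple}
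q_p(\gamma)=c_2\,\Bigl|\int_{\mathbb T_p}\gamma\,\Bigr|^2
\end{equation}
for $j=2$, where $\mathbb T_p$ is the vanishing torus. For $j=1$, a compact double curve $\Gamma$ without triple points contributes
\begin{equation}\label{eq:double}
q_\Gamma(\gamma)=c_1\,\sqrt{-1}\int_\Gamma\gamma_\Gamma\wedge\bar\gamma_\Gamma ,
\end{equation}
where $\gamma_\Gamma\in H^1(\Gamma)$ is obtained by integrating $\gamma$ over the vanishing circles. The constants $c_1$ and $c_2$ are universal and nonzero.

Take for $\gamma$ the class of $\omega$, and let $\sigma\to0$. Then $\int_{\mathbb T_p}\gamma$ and $\gamma_\Gamma$ tend to nonzero multiples of the residues of $\omega$. Since $\omega$ is a generator, the limits of \eqref{eq:triple} and \eqref{eq:double} are positive multiples of $c_2$ and $c_1$ respectively. So a nonempty sum of contributions of the same type is never the zero form.

\emph{Step 3. The isolated cases.} Suppose either that $j=k(y)=2$, or that $j=k(y)=1$ and $y$ is an isolated singular point of the central fibre. Let $K$ be the part of $\{\sigma=0\}\subset\cZ$ over a smaller closed ball. By Lemma \ref{lem:toric}(3), $\cZ$ is trivial and $N^j=0$ outside $K$. The set $E^{(j)}$ lies in $K$. By Lemma \ref{lem:toric}(1) and (2), it has a neighbourhood on which $\cZ$ is trivial and $N^j=0$ outside $E^{(j)}$.

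For general $t$, the operator $N^j$ vanishes on $\psi_t$ outside $E^{(j)}$. This follows from the position of the lc centres of $\cZ_t$ and from Step 2 applied to $\cZ_t$. Hence $q_K=q_{E^{(j)}}$. Both forms are independent of $t$, so this equality also holds at $t=0$.

At $t=0$, the set $A$ of points outside $E^{(j)}$ with $k=j$ is compact, and $q_K=q_{E^{(j)}}+q_A$. Thus $q_A=0$, and $A$ is empty by Step 2. This proves the lemma in the isolated cases, and in particular whenever $j=2$.

\emph{Step 4. The remaining cases.} Let $k(z)=1$. Then $z$ lies on the image $\Gamma'\subset\cZ_0$ of a double curve $\Gamma$ of $\mathcal W$. This image is an lc centre of dimension at most one.

Suppose $k(y)=2$. By (F4), $\Gamma$ contains a triple point over $y$. By Step 3 its image lies in $E^{(2)}$. The local form in Lemma \ref{lem:toric}(1) then shows that $\Gamma'\subset E^{(1)}$.

Suppose that $k(y)=1$ and that a double curve $C$ passes through $y$. By (F4), $\Gamma$ dominates $C$. By Lemma \ref{lem:toric}(3) at a general point of $C$, the curve $\Gamma'$ lies in an lc centre of $(\cZ,\dv\sigma)$ of codimension two. So again $\Gamma'\subset E^{(1)}$.
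\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:good}]
Let $z\in\pi^{-1}(y)$. If $z\in E^{(1)}$, then $\cZ$ is trivial at $z$ by Lemmas \ref{lem:key} and \ref{lem:toric}. Otherwise $k(z)=0$, and either $\cZ$ is smooth over the base at $z$ or Lemma \ref{lem:duval} applies with $G$ the stabilizer of $z$. Thus $Z$ is trivial at all but finitely many points over $P$. At each of these we take the quotient of the modification given by Lemma \ref{lem:duval}. Its centre is a section over $T$ along which the deformation is nontrivial. This proves (1).

Assertion (2) is clear at trivial points. At the others, $F$ is locally $(U_0\times T)/G$. The subset $F^\circ$ is the image of the nonsingular points whose stabilizer acts trivially on $U_0\times T$, so it is a product as well.
\end{proof}

\section{Proof of Theorem \ref{thm:criterion}}\label{sec:proof}

By Proposition \ref{prop:good}, it remains to show that the data are good at $(P,o)$. Until Section \ref{ssec:several} we assume $\dim T=1$ and use only goodness at the points $x\ne P$.

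\subsection{Descent along a blowing-up}

\begin{prop}\label{prop:descent}
Let $B$ be obtained from $B_0$ by blowing up points over $o$, and let $b\in B$ lie over $o$. Let $B'\to B$ be the blowing-up of $b$, with exceptional curve $\Lambda$. If the data are good at $(P,\lambda)$ for every $\lambda\in\Lambda$, then they are good at $(P,b)$.
\end{prop}

\begin{proof}
Choose coordinates at $b$ such that $D=\{\beta_1\beta_2=0\}$ contains $\{s=0\}$. Let $D'$ be the total transform of $D$. The points of $\Lambda$ at which $D'$ is nonsingular form a copy of $\C^*$.

\emph{Step 1. There is a stable model over a Kummer cover.} Suppose not. By Lemma \ref{lem:kummer}, some component $F$ of $S\subset Y_B$ meets the fibre over $(P,b)$ and is mapped to $b$. The data are good at $(x,b)$ for $x\neq P$, so $F$ lies over the single point $(P,b)$. In particular $F$ is projective and $K+\DD+S$ is ample on it.

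The models $Y_B$ and $Y_{B'}$ have the same section algebra over $X_B$. Hence $Y_{B'}\dashrightarrow Y_B$ extracts no divisor. So $F$ appears on $Y_{B'}$, and on its modification $Z$ chosen as in Section \ref{sec:good}. There it lies over $\{P\}\times\Lambda$, and it dominates $\Lambda$ because all points of $\Lambda$ are good.

Consider the open set $F^\circ\subset Z$ over $\C^*$. Take sections of a multiple of $K+\DD+S$ on $Y_B$ that embed $F$. Their residues are regular on $F^\circ$, and by adjunction they have at most logarithmic poles at infinity. So $F^\circ$ is of log general type.

On the other hand, by Proposition \ref{prop:good}(2), the pair $(F,F\setminus F^\circ)$ is locally trivial over $\C^*$. Its canonical resolution is therefore snc relative to $\C^*$. Complete it to a projective snc pair over $\mathbb P^1$, with the fibres over $0$ and $\infty$ in the boundary. The logarithmic form $d\lambda/\lambda$ has no zeros on this pair. This contradicts (F5).

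This finishes the proof if $d=1$. Let $d=2$, and let $\cY$ be a stable model at $(P,b)$ over the cover $\beta_i=\sigma_i^n$.

\emph{Step 2. A non-principal thickness produces a moving zero.} Suppose that $I_C$ is not principal for a double curve $C$ that meets the fibre over $P$. By goodness at the other points, $C$ is contracted to $P$. So $C$ is projective and $(K+\DD)\cdot C>0$.

Write $I_C$ as a monomial times an ideal of finite colength, and let $e>0$ be the order of the latter. The function $h$ of \eqref{eq:morse} is then this monomial times
\[
\sum_{j=0}^e\sigma_1^{e-j}\sigma_2^jg_j(w)+\text{terms of higher order in }\sigma_1,\sigma_2 .
\]
The blowing-up of the origin in the $(\sigma_1,\sigma_2)$-plane is locally a Kummer cover of $B'$. So all thicknesses become principal on it. Hence $g_0g_e\not\equiv0$, and there is no $\lambda$ for which $g(w,\lambda)=\sum\lambda^jg_j(w)$ vanishes identically in $w$. In the chart $\sigma_1=\sigma$, $\sigma_2=\sigma\lambda$, with $\lambda\in\C^*$, the family takes the form
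\begin{equation}\label{eq:moving}
xy=\sigma^a\wt g(w,\sigma,\lambda),\qquad \wt g(w,0,\lambda)=g(w,\lambda).
\end{equation}
By Lemma \ref{lem:cartier}, the zero set of $g$ does not depend on the coordinates. It is therefore an algebraic curve in $C^\circ\times\C^*$, for a dense open subset $C^\circ\subset C$. Since $e>0$, one of its components dominates both factors.

Let $\wt C$ be the normalization of a component, lying over $C$, of the conductor in the normalized fibre. By adjunction,
\begin{equation}\label{eq:hyperbolic}
\deg(K_{\wt C}+\Diff)>0 .
\end{equation}
Let $R$ be the normalization of a closed irreducible curve in $\wt C\times\C^*$ over the component found above. It is finite over $\C^*$ and dominates $\wt C$.

Fix a point of $R$ over $(p,\lambda_0)$, and let $y\in\cY_b$ be the image of $p$. Take the index one cover of $\cY$ at $y$, with a generator $\omega$ of its relative dualizing sheaf. Choose a branch $C'$ of its normalized conductor over $(\wt C,p)$, with coordinate $w$, and let $r$ be the ramification index of $C'\to\wt C$. The form $\Res\omega$ on $C'$ is a unit times either $dw$ or $dw/w$. Accordingly, the coefficient of $\Diff$ at $p$ is $1-1/r$ or $1$. The branch of $R$ lifts to a nonconstant Puiseux series $w(\lambda)$ with $w(\lambda_0)=0$.

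\emph{Step 3. The form $\Res\omega$ has no pole, and $w(\lambda)$ is single-valued.} Lemma \ref{lem:milnor} applies to the pull-back of the cover at $(\sigma,\lambda)=(0,\lambda_0)$. Fix a small $w_0\ne0$, then a much smaller closed disc $\mathbb D$ centred at $\lambda_0$, and a point $\lambda_1\in\partial\mathbb D$. Let $\Omega\subset C'\setminus\{0\}$ be a closed annulus whose interior contains $w_0$ and all values of $w(\lambda)$ on $\partial\mathbb D$. The two sheets of the fibre are ordered along $\Omega$, and line bundles on the Stein compact set $\Omega\times\mathbb D$ are trivial. So, for small $\sigma$, we have coordinates \eqref{eq:moving} on an immersed neighbourhood of this set.

Fix a small $\sigma\ne0$. Let $\lambda$ run $m$ times around $\partial\mathbb D$, starting from $\lambda_1$, and follow continuously a zero $w_\sigma(\lambda)$ of $\wt g$ close to $w(\lambda)$. Join $w_0$ to this zero by a continuously varying path in $\Omega$. The circles $|x|=|y|$ over the path shrink to a point at its end. So they form a chain $c(\lambda)\subset M_{\sigma,\lambda}$ whose boundary is the circle over $w_0$.

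Let $c$ and $c'$ be the initial and final chains. Their difference is a cycle in $M_{\sigma,\lambda_1}$. In the total space over $\mathbb D$, it is homologous to the torus swept out by the circles over $w_0$. This torus bounds, since those circles are defined for all $\lambda\in\mathbb D$. By Lemma \ref{lem:milnor}, $c'-c$ is therefore homologous to zero in $M_{\sigma,\lambda_1}$, and $\int_{c'-c}\omega=0$.

In our coordinates $\omega=\varphi\,\frac{dx}x\wedge dw$ with $\varphi$ holomorphic. On $x=y=\sigma=0$ we have $\varphi\,dw=\pm\Res\omega$, which does not depend on $\lambda$. Letting $\sigma\to0$, we obtain
\[
\int_{\gamma_m}\Res\omega=0 ,
\]
where $\gamma_m$ is the path described by $w(\lambda)$ during the $m$ turns. For suitable $m$ this path is closed and has positive winding number about $0$. Hence $\Res\omega$ has no pole. Its primitive is then injective near $0$, so $\gamma_1$ is already closed. This proves the claim.

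\emph{Step 4. Conclusion.} By Step 3, $R\to\C^*$ is \'etale, so $R\simeq\C^*$. The map $R\to\wt C$ omits the points where $\Diff$ has coefficient $1$. Over a point with coefficient $1-1/r$, it factors locally through $C'$, so its ramification index is divisible by $r$. The Riemann--Hurwitz formula now gives $\deg(K_{\wt C}+\Diff)\le0$. This contradicts \eqref{eq:hyperbolic}.
\end{proof}

\subsection{One parameter}\label{ssec:onepar}
Suppose that the data are not good at $(P,o)$. By Proposition \ref{prop:descent} there is an infinite sequence of infinitely near points $o=b_0,b_1,\dots$ such that they are good at no $(P,b_i)$.

We use the toroidalization theorem of \cite[Theorem 1.1]{ADK} and \cite[\S4]{AK}, for each component of $Y^\circ$ separately. After projective birational modifications of source and target, $Y_{B_0}\to B_0$ becomes an equidimensional toroidal morphism $Y_1\to B_1$. Here $B_1$ is nonsingular, $Y_1$ is $\Q$-factorial, and the toroidal boundaries contain the exceptional divisors and the preimages of $\DD$ and of $\{s=0\}$. The morphism stays toroidal if we add transverse branches to make a given point of $B_1$ a node of the boundary. The lc model is computed from $Y_1$, so none of its divisors is mapped to a point of $B_1$. By Lemma \ref{lem:kummer}, there is a stable model over a Kummer cover at every point of $B_1$ over $o$.

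For large $i$, a neighbourhood of $b_i$ maps to $B_1$ by a composition of point blowings-up. Hence there is a stable model at $(P,b_i)$ over a Kummer cover.

Let $I$ be the product of the thicknesses of its double curves that meet the fibre over $P$. This ideal is invariant under the Galois group of the cover. The quotient of its blowing-up is a modification of a neighbourhood of $b_i$. For $j\gg i$, a neighbourhood of $b_j$ maps to this quotient. By normality, a suitable Kummer cover at $b_j$ maps to the blowing-up of $I$. There $I$ is principal, and so is each of its factors. Thus the data are good at $(P,b_j)$, which is a contradiction.

\subsection{Several parameters}\label{ssec:several}
Let $l\ge2$. We now know that the data are good at $P$ after restriction to any nonsingular curve $T'\subset T$ through $0$.

Let $\cY$ be the lc model over a cover $s=\sigma^n$ for which $\dv\sigma$ is reduced. It is locally stable for $t$ in a dense open subset of $T$. Fix a curve $T'$ that meets this subset, and increase $n$ so that there is a stable model $\cY'$ over $T'$.

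Let $\theta$ be a section of $m(K+\DD)$ on $\cY$ over a neighbourhood of $P$, regarded as a relative form. The two models agree for $\sigma\ne0$ and over the general point of $T'$. So the restriction of $\theta$ is regular on $\cY'$ in codimension one, and hence everywhere. Restricting further to $t=0$, we see that
\begin{equation}\label{eq:logpoles}
\theta|_{t=0}\otimes(d\sigma/\sigma)^m\ \text{ has at most logarithmic poles along all divisors.}
\end{equation}

Put $V_0=\cY$, and let $V_i$ be the normalization of the closure of $\{t_i=0,\ \sigma\ne0\}$ in $V_{i-1}$. By adjunction, $K+\DD$ pulls back to $K_{V_i}+\DD_i$ with $\DD_i$ effective. We show by descending induction that
\[
\Bigl(V_i,\ \DD_i+\dv\sigma+\sum_{j>i}\dv t_j\Bigr)
\]
is lc near the fibre over $P$. For $i=l$ this follows from \eqref{eq:logpoles}, because the sections $\theta$ generate $m(K+\DD)$ for suitable $m$.

Assume the assertion for $i$. By inversion of adjunction \cite{Ka}, the pair on $V_{i-1}$ is lc near the image of $V_i$. A component of $\{t_i=0\}$ contained in $\sigma=0$ has coefficient at least $2$, so it cannot meet this image. Hence the image is open and closed in $\{t_i=0\}$.

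By the first two assumptions of Theorem \ref{thm:criterion}, the Stein factorization of $V_{i-1}\to X$ has the same pure dimension as $V_{i-1}$, and the set $\{t_i=\sigma=0\}$ has codimension two in it. So the image of $V_i$ meets every connected component of the fibre over $P$. It therefore contains the whole fibre, which proves the assertion for $i-1$.

For $i=0$ we conclude from (F1) that $\cY$ is a stable model at $(P,o)$. Finally, let $C$ be a double curve that meets the fibre over $P$. The restriction of $I_C$ over any line through $0$ in the coordinates $t$ is principal. It therefore equals $(\sigma^a)$, where $a$ is determined by the restriction to $t=0$. Hence $I_C=(\sigma^a)$, and the data are good at $(P,o)$. This completes the proof of Theorem \ref{thm:criterion}. \qed

\end{document}
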